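\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\sgn}{\operatorname{sign}}

\begin{document}

\title[Regular or stochastic contracting Lorenz flows]{Density of hyperbolicity, typical dynamics and logarithm law for symmetric contracting Lorenz flows with saddle index close to one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is $s_0>1$ such that, for every real exponent $s\in(1,s_0)$, hyperbolic maps are dense in the family $1-a|x|^s$ and almost every map of the family is hyperbolic or Collet--Eckmann. The proof uses real methods only. We apply this to the symmetric \emph{contracting Lorenz} flows with saddle index $s$. For almost every parameter, either periodic sinks attract almost every orbit, or the flow has physical measures that satisfy the logarithm law and the Poincar\'e map has exponential decay of correlations up to a finite period.
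\end{abstract}

\maketitle

\section{Introduction}

A statistical description of a dynamical system starts from its \emph{physical measures}, which give the time averages of a set of orbits of positive volume. Rates of mixing, recurrence and hitting times are then studied with respect to these measures. When the system depends on a parameter, the first question is for which parameters such a description exists. Palis conjectured that in a typical family it exists for almost all of them \cite{Pa}.

We consider this question for the \emph{contracting Lorenz flow} of \cite{ACT,Ro}. Rovella \cite{Ro}, following \cite{BC}, found a set of parameters of positive measure for which this flow has a strange attractor. For these parameters, Metzger \cite{Me} constructed the physical measure and Alves and Soufi \cite{AS} studied the one dimensional map. Galatolo, Nisoli and Pacifico \cite{GNP} proved exponential decay of correlations for the Poincar\'e map and a logarithm law for the flow. Rovella's parameters are selected by an exclusion procedure near one special flow, and these results do not describe the remaining ones.

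The geometric flow of \cite{GNP} has the symmetry of the Lorenz equations, and its dynamics reduces to that of
\begin{equation}\label{eq:family}
f_a(x)=1-a|x|^s,\qquad x\in[-1,1],\quad 0<a\le 2,
\end{equation}
where $s>1$ is the saddle index of the equilibrium. We call $a$ \emph{hyperbolic} if $f_a$ has a cycle with multiplier of modulus less than one. We call it \emph{Collet--Eckmann} if $|Df_a^n(1)|$ grows exponentially.

For $s=2$ there is a complete answer. Hyperbolic parameters are dense, by Graczyk and \'Swi\c atek \cite{GrS} and Lyubich \cite{L1}. Almost every other parameter has an absolutely continuous invariant measure \cite{L2} and is Collet--Eckmann \cite{AM}. These theorems were extended to analytic families and to higher even degrees \cite{ALM,KSS,ALS,Cl}. Their proofs use a complex extension of the map across its critical point. In a flow, however, $s$ is a ratio of eigenvalues. It is typically not an integer, and then there is no such extension. To our knowledge, neither density of hyperbolicity nor the dichotomy was known in \eqref{eq:family} for any non-integer $s$. We prove both for an interval of exponents.

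\begin{maintheorem}\label{teoA}
There is $s_0>1$ such that, for every $s\in(1,s_0)$, Lebesgue almost every $a\in(0,2]$ is either hyperbolic or Collet--Eckmann.
\end{maintheorem}

\begin{maintheorem}\label{teoB}
For every $s\in(1,s_0)$, the hyperbolic parameters are open and dense in $(0,2]$. The kneading sequence of $f_a$ is monotone in $a$. A kneading sequence that belongs to no hyperbolic parameter belongs to at most one parameter.
\end{maintheorem}

Next we return to the flow $X_a^t$ and its Poincar\'e map $F_a$ on the section $\Sigma$ (see Section \ref{s.flow}). Let $\tau_r^{F_a}(z,z_0)$ and $\tau_r^{X_a}(z,z_0)$ be the times that the orbit of $z$ needs to enter the ball $B_r(z_0)$ under the map and under the flow. Let
\[
d_\mu(z_0)=\lim_{r\to0}\frac{\log\mu(B_r(z_0))}{\log r}
\]
be the local dimension of a measure $\mu$ at $z_0$, when this limit exists and is finite.

\begin{maintheorem}\label{teoC}
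Let $s\in(1,s_0)$. For almost every $a\in(0,2]$ one of the following holds.
\begin{enumerate}
\item Almost every orbit of $X_a^t$ through $\Sigma$ converges to one of at most two attracting periodic orbits.
\item $F_a$ has one or two ergodic physical measures. They have absolutely continuous marginals, their basins cover almost all of $\Sigma$, and each generates a physical measure of the flow. Each such measure $\mu$ is, for some $p\ge1$, the average of $p$ measures that are invariant under $F_a^p$ and have exponential decay of correlations for Lipschitz observables. At every interior point $z_0$ of $\Sigma$ where $d_\mu(z_0)$ exists,
\[
\lim_{r\to0}\frac{\log\tau_r^{F_a}(z,z_0)}{-\log r}
=\lim_{r\to0}\frac{\log\tau_r^{X_a}(z,z_0)}{-\log r}=d_\mu(z_0)
\quad\text{for $\mu$-almost every }z.
\]
\end{enumerate}
The first alternative holds on an open and dense set of parameters.
\end{maintheorem}

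The main difficulty is \emph{transversality}: one has to show that the critical orbit moves quickly with the parameter. In families that push both branches of an increasing Lorenz map in the same direction \cite{MM}, its velocity is a sum of terms of one sign. In \eqref{eq:family} the terms have both signs, and at a deep return they can cancel almost completely. We prove by induction on scales that the signed sum stays positive, and that its ratio to the sum of absolute values is at least a small power of the scale. This holds for all combinatorics, including arbitrarily long saddle-node cascades. We then show that renormalization expands the parameter, and that the inverse expansion factors have sum less than one.

Several ingredients come from earlier work. Treating $s-1$ as a small parameter is the idea of Collet, Eckmann and Lanford \cite{CEL}, who used it for period doubling. The transversality sum appears in \cite{BC,Ts}, and our first estimate on it is a variant of a known estimate for tent maps \cite{BM}. Expansion of the parameter under renormalization is the mechanism of \cite{L2}. The last step of Theorem \ref{teoA}, from summability to exponential growth, is a theorem of Gao and Shen \cite{GaS}. Monotonicity of kneading sequences is classical for $s=2$ \cite{MT} and was studied for other exponents in \cite{LSS}. Benedicks and Rodrigues have announced it for all $s>1$ \cite{BR}. We do not use their result, and we claim no priority for that part of Theorem \ref{teoB}.

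We do not compute $s_0$, and the value our proof gives is very close to $1$. We prove nothing for $s\ge s_0$. Indices close to $1$ are the ones that occur when contracting Lorenz attractors are born from a resonant double homoclinic loop \cite{MPS}.

\subsection{Organization of the text}
Section \ref{s.flow} describes the flow. Section \ref{s.class} introduces a class of one dimensional families adapted to renormalization and states Theorem \ref{t:main}, our main technical result. Section \ref{s.scales} contains the induction on scales. Section \ref{s.param} contains the parameter estimates and the proof of Theorem \ref{t:main}. Theorems \ref{teoA} and \ref{teoB} are proved in Section \ref{s.AB}, and Theorem \ref{teoC} in Section \ref{s.loglaw}. Section \ref{s.app} is an appendix on neutral cycles.

\section{The contracting Lorenz flow}\label{s.flow}

We use the geometric model of \cite[Section 2]{GNP}. Near the origin the vector field is linear, with eigenvalues $-\lambda_2>-\lambda_3>\lambda_1>0$. The saddle index is $s=-\lambda_3/\lambda_1$. Orbits that leave this region are carried back, in bounded time and by an affine map, to a square $\Sigma$ transverse to the flow.

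Rescale the square to $\Sigma=[-1,1]^2$. The return map is then
\[
F_a(x,y)=(T_a(x),G(x,y)),\qquad T_a(x)=\pm\sgn(x)\,f_a(x).
\]
Here $a$ is $2^{1-s}$ times the expansion coefficient of the outer flow in \cite{GNP}. The sign $+$ gives the decreasing branches used there, and the sign $-$ gives increasing branches. Everything below applies to both signs. We use only two further properties:
\begin{itemize}
\item[(a)] $G$ is Lipschitz on each of the halves $x>0$ and $x<0$, and contracts vertical distances by a factor at most $1/2$;
\item[(b)] the return time is comparable to $1-\log|x|$.
\end{itemize}

The map $T_a$ is a factor of the two-point extension
\begin{equation}\label{eq:ext}
(x,\iota)\mapsto\big(f_a(x),\pm\iota\sgn(x)\big),\qquad \iota\in\{-1,1\},
\end{equation}
through the projection $(x,\iota)\mapsto\iota x$.

The Schwarzian derivative of $f_a$ is negative. By Singer's theorem, a cycle of $f_a$ with multiplier of modulus at most one attracts the critical orbit. If $a$ is hyperbolic, the attracting cycle attracts almost every point. See \cite{MS} for these facts.

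\section{A class of one dimensional maps}\label{s.class}

From now on
\[
s=1+\eps,\qquad \sigma=\eps^{1/4},
\]
and $\eps>0$ is small. The letter $C$ and the symbol $O(\cdot)$ refer to absolute constants. The symbol $o(1)$ denotes a quantity that tends to $0$ with $\eps$, uniformly in all other data. The norm $\|\cdot\|$ is the supremum norm.

\begin{defi}
The class $\cN$ consists of the maps $f(x)=1-\varphi(|x|^s)$ of $[-1,1]$ with $\varphi\in C^3([0,1])$, $\varphi(0)=0$, $\varphi'=e^{\theta}$ and
\[
a(f):=\varphi(1)\in[1,2],\qquad \|\theta'\|+\|\theta''\|\le\sigma^2a(f).
\]
A family $(f_t)_{t\in I}$ in $\cN$, indexed by an interval $I$, is \textbf{admissible} if $a(f_t)=e^t$, the functions $\theta_t(y)$ and $\theta'_t(y)$ are $C^1$ in $(t,y)$, and $\|\partial_t\theta_t'\|\le\sigma$.
\end{defi}

The family \eqref{eq:family}, restricted to $a=e^t\in[1,2]$, is admissible. For $f\in\cN$ and $a=a(f)$ we have
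\begin{equation}\label{eq:basic}
\begin{gathered}
f(x)=1-a|x|+o(1),\qquad |f'(x)|=(1+o(1))\,a|x|^\eps,\\
|(\log|f'|)'(x)|\le |x|^{-1},\qquad |(\log|f'|)''(x)|\le |x|^{-2}.
\end{gathered}
\end{equation}

In an admissible family $\int_0^1\partial_t\theta\,\varphi'=\varphi(1)$. Hence $\partial_t\theta=1+O(\sigma)$, and $w_t=-\partial_tf_t$ satisfies $w_t(x)=a|x|+o(1)$. We call a function $w$ a \textbf{direction} for $f$ if it is $3$-Lipschitz, $w(0)=0$ and $\big|w(x)-a|x|\big|\le10^{-3}$. Thus $w_u$ is a direction for $f_t$ whenever $|u-t|\le10^{-4}$.

Put
\[
c_n=f^n(0),\qquad \Lambda_n=Df^n(c_1),\qquad
S_n=S_n(w)=-\sum_{j=1}^{n-1}\frac{w(c_j)}{\Lambda_j}.
\]
In a family we take $w=w_t$ unless another direction is specified. By the chain rule, as long as $\Lambda_{n-1}\neq0$,
\begin{equation}\label{eq:velocity}
\partial_tc_n=\Lambda_{n-1}S_n .
\end{equation}

\begin{defi}
A parameter $t$ is of \textbf{type P} if $f_t$ has a cycle with multiplier of modulus at most one. It is of \textbf{type S} if $\sum_n|\Lambda_n|^{-1}<\infty$ and $S_\infty>0$.
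\end{defi}

\begin{thm}\label{t:main}
If $\eps$ is small enough, the following holds in every admissible family.
\begin{enumerate}
\item Almost every parameter is of type P or of type S.
\item If $0$ has period $n$ under $f_t$, then $S_n>0$.
\end{enumerate}
\end{thm}

\section{Transversality at small scales}\label{s.scales}

In this section we fix one map $f\in\cN$ with $a=a(f)\ge1.4$. Set
\[
r_0=1.9^{-1/\sigma},\qquad r_*=e^{-1/\sigma^2}<r_0 .
\]
Then $r_*^\eps=1-o(1)$. For any fixed $\gamma>0$, the numbers $r_0^\gamma$ and $r_*^{\gamma\sigma}$ tend to zero faster than every power of $\eps$. We use this to absorb constants and powers of $\eps$ without further comment.

\subsection{Good scales}
Write $B(r)=(-r,r)$. The \emph{landing time} of $x$ at scale $r$ is the least $k\ge0$ with $f^k(x)\in B(r)$. It may be infinite. Define
\[
W(r)=\sup_x\sum_{0\le j\le k}\frac1{|Df^j(x)|},\qquad
V(r)=\sup_{x:\,k<\infty}\ \sum_{0\le j\le k}\frac{|Df^j(x)|}{|Df^k(x)|},
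\]
where $k$ is the landing time of $x$. Let $n(r)\le\infty$ be the least $n\ge1$ with $c_n\in B(r)$, and put $S(r)=S_{n(r)}(w)$. If $1\le m\le n(r)$ and $m$ is finite, then considering the orbit of $c_m$ gives
\begin{equation}\label{eq:tail}
\sum_{m\le j<n(r)}|\Lambda_j|^{-1}\le W(r)/|\Lambda_{m-1}|.
\end{equation}

Down to the scale $r_*$, the map behaves like a tent map.

\begin{lemma}\label{l:tent}
If $r_*\le r\le r_0$, then $W(r)\le4$, $V(r)\le4$, and $S(r)\ge1/5$ for every direction.
\end{lemma}

\begin{proof}
Outside $B(r_*)$ we have $|f'|\ge(1-o(1))a\ge1.39$. This gives the bounds on $W$ and $V$. Up to $o(1)$, we have $c_2=1-a$, $\Lambda_1=-a$ and $\Lambda_2=-a^2$. So $n(r)\ge3$, and with $A=(2a-1)/a\ge1.28$,
\[
S(r)\ge A-\sum_{j\ge3}a^{1-j}|c_j|-0.004-o(1).
\]
The quantity $|x|+|f(x)|/a$ is at most $A+o(1)$ for all $x$, and at most $1/a+o(1)$ when $|x|\le1/a$. Group the terms of the series in consecutive pairs. If $a\ge1.5$, the series is at most $A/(a^2-1)\le0.8A$, up to $o(1)$. If $a\le1.5$, then $|c_3|\le0.45<1/a$, and the series is at most
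\[
a^{-3}+\frac{A}{a^2(a^2-1)}\le0.82A,
\]
again up to $o(1)$. In both cases $S(r)\ge1/5$.
\end{proof}

\begin{defi}
A scale $r\le r_0$ is \textbf{good} if the following three conditions hold.
\begin{itemize}
\item[(G1)] If $x\in B(r)$ first returns to $B(r)$ at time $k\ge1$, then $|Df^{k-1}(f(x))|\ge r^{-\sigma}$.
\item[(G2)] $|Df^k(x)|\ge1$ whenever $x$ has finite landing time $k$, and $V(r)\le4(\log r/\log r_0)^6$.
\item[(G3)] $W(r)<\infty$, and $W(r)\le20\,r^{-\sigma/10}S(r)$ for every direction.
\end{itemize}
\end{defi}

The scale $r_0$ is good. Indeed, Lemma \ref{l:tent} applies, and returns to $B(r_0)$ take at least three iterates, with $1.39^2>1.9=r_0^{-\sigma}$.

Since $r^{-\sigma}=1.9^{\log r/\log r_0}$, a good scale satisfies $V(r)\le Cr^{-\sigma}$. Let $R$ denote the first return map to $B(r)$ at a good scale $r$. By (G1) and \eqref{eq:basic}, wherever $R$ is defined,
\begin{equation}\label{eq:gain}
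|R'(x)|\ge|x|^\eps,\qquad\text{and}\qquad
|R'(x)|\ge1.39\,r^{-\sigma+1.5\eps}\ge2.5\ \text{ if }|x|\ge r^{3/2}.
\end{equation}

To pass to a smaller scale, we group the returns to $B(r)$ into expanding blocks.

\begin{lemma}\label{l:blocks}
Let $r$ be good, $0<r'\le r^{3/2}$ and $H\ge1$. Suppose that each $x\in B(r)\setminus B(r')$ is assigned $p=p(x)\in\{1,2,\dots,\infty\}$ such that $R^i(x)$ is defined and lies outside $B(r')$ for $0\le i<p$, and
\begin{equation}\label{eq:M1}
\sum_{0\le i<p}|DR^i(x)|^{-1}\le H .
\end{equation}
Suppose also that, whenever $p<\infty$ and $R^p(x)$ is defined,
\begin{equation}\label{eq:M2}
|DR^p(x)|\ge1.8,\qquad \sum_{i=1}^p|DR^i(x)|\le3|DR^p(x)| .
\end{equation}
Then \textup{(G2)} holds at $r'$, and $W(r')\le4H(r')^{-\eps}W(r)$.
\end{lemma}

\begin{proof}
Follow an orbit until its landing time $k$ at scale $r'$. It consists of a landing at scale $r$ followed by consecutive blocks of $p(\cdot)$ returns. Hence $|Df^k(x)|\ge1$ if $k<\infty$.

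Let $\tau$ run over the times of the visits to $B(r)$. By \eqref{eq:M1} and \eqref{eq:M2},
\[
\sum_{\tau\le k}\frac{|Df^\tau(x)|}{|Df^k(x)|}\le1+3\sum_{l\ge0}1.8^{-l}<8,\qquad
\sum_{\tau<k}\frac1{|Df^\tau(x)|}\le H\sum_{l\ge0}1.8^{-l}=2.25H,
\]
where the first inequality is for finite $k$.

The stretch of orbit that ends at a visit $\tau$ contributes at most $V(r)|Df^\tau(x)|$ to $\sum_j|Df^j(x)|$. So $V(r')\le8V(r)$. This gives (G2), because $(3/2)^6>8$.

The stretch that follows a visit $\tau<k$ contributes at most $W(r)(r')^{-\eps}/|Df^\tau(x)|$ to $\sum_j|Df^j(x)|^{-1}$. The initial stretch contributes at most $W(r)$. This gives the bound on $W(r')$.
\end{proof}

We call a good scale $r$ \textbf{resonant} if (G1) fails at the scale $r^{3/2}$.

\begin{lemma}\label{l:nonres}
If $r$ is good and not resonant, then $r'=r^{3/2}$ is good. If in addition $r'<r_*$, then
\begin{equation}\label{eq:increment}
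\sum_{n(r)\le j<n(r')}|\Lambda_j|^{-1}\le\tfrac13r^{\sigma/2}S(r),\qquad |S(r')-S(r)|\le r^{\sigma/2}S(r).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:gain}, Lemma \ref{l:blocks} applies with $p=1$ and $H=1$. This gives (G2) and
\[
W(r')\le4r^{-1.5\eps}W(r)\le80\,r^{-1.5\eps-\sigma/10}S(r).
\]
If $r'\ge r_*$, then (G3) follows from Lemma \ref{l:tent}. Let $r'<r_*$. If $n(r)$ is finite, (G1) applied to $x=0$ gives $|\Lambda_{n(r)-1}|\ge r^{-\sigma}$, and \eqref{eq:increment} follows from \eqref{eq:tail} and $\|w\|\le3$. If $n(r)=\infty$, then \eqref{eq:increment} is trivial. In both cases $S(r)\le2S(r')$, and so $W(r')\le20\,r^{-0.15\sigma}S(r')$. This is (G3) at $r'$.
\end{proof}

\subsection{Resonant scales}
At a resonant scale the return map has a central branch that is almost a pure power.

\begin{lemma}\label{l:res}
Let $r$ be resonant, $\rho=r^{1.2}$ and $k=n(r)$. Then $k<\infty$, $|c_k|\le r^{1.4}$, and every $y\in B(\rho)$ first returns to $B(r)$ at time $k$. For $y\in B(\rho)$ the following hold.
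\begin{enumerate}
\item $\sum_{j<k}|Df^j(f(y))|\le r^{-0.01}$, and $Df^j(f(y))=\Lambda_j(1+O(r^{0.19}))$ for $0\le j<k$.
\item $|R'(y)|$ is an increasing function of $|y|$. It equals a constant times $|y|^\eps(1+O(r^{0.19}))$.
\item For every direction,
\[
-\sum_{j=0}^{k-1}\frac{w(f^j(y))}{Df^j(f(y))}=S(r)\big(1+O(r^{0.18})\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
There is $x\in B(r^{3/2})$ whose first return to $B(r^{3/2})$, at some time $k$, satisfies $|Df^{k-1}(f(x))|<r^{-1.5\sigma}$. We will see that $k=n(r)$.

If the orbit visited $B(r)$ at an intermediate time, then (G1) and \eqref{eq:gain} would make this derivative at least $1.39\,r^{-2\sigma+1.5\eps}$. This is impossible. So $k$ is the first return time of $x$ to $B(r)$, and
\[
\sum_{j<k}|Df^j(f(x))|\le V(r)\,r^{-1.5\sigma}\le r^{-0.005}.
\]

Now move $y$ continuously from $x$ inside $B(\rho)$. As long as $Df^j(f(y))$ stays within a factor $2$ of $Df^j(f(x))$ for all $j<k$, we have
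\[
\sum_{j=1}^k|f^j(y)-f^j(x)|\le Cr^{1.19}.
\]
Then $|f^j(y)|\ge r/2$ for $0<j<k$, and \eqref{eq:basic} improves the factor $2$ to $1+O(r^{0.19})$. So these estimates hold on all of $B(\rho)$. This proves (1), and shows that $f^k(y)\in B(r)$.

The argument that excluded intermediate visits to $B(r)$ for $x$ now excludes them for $y$. Taking $y=0$ gives $k=n(r)$ and $|c_k|\le r^{3/2}+3r^{1.49}\le r^{1.4}$.

The second part of (2) follows from (1) and from the distortion bound $1+O(\rho)$ for $\varphi'$ on $[0,\rho^s]$. For $0<y<\rho$,
\[
(\log|R'|)'(y)=\eps/y+O(r^{-1.01})>0,
\]
which gives the first part.

Finally, by (1) and the Lipschitz bound on $w$, the sum in (3) differs from $S(r)$ by $O(r^{0.19}W(r))$. Now use (G3).
\end{proof}

Put $c=|c_k|$. If $c_k<0$, we conjugate $R$ by $y\mapsto-y$, so that $R(0)=c$. On $B(\rho)$ the map $R$ is even, and it is either convex or concave. When $c>0$, it is concave exactly when $c_k\Lambda_{k-1}>0$.

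We call the resonant scale $r$ \textbf{trapping} in each of the following cases:
\begin{itemize}
\item $c=0$;
\item $R$ is convex and has a fixed point in $[0,\rho)$;
\item $R$ is concave and $R(c)\ge-c$.
\end{itemize}
The next lemma is the main step of the induction.

\begin{lemma}\label{l:escape}
If $r$ is resonant and not trapping, then $r'=c^2$ is good.
\end{lemma}

\begin{proof}
Write $x_i=R^i(x)$. Call $x\in B(r)\setminus B(r')$ \emph{slow} if $R(x)$ is defined and $|R'(x)|<1.8$. By \eqref{eq:gain}, slow points lie in $B(r^{3/2})$. To the points of $B(r)\setminus B(r')$ that are not slow we assign $p=1$.

If $x$ is slow or belongs to $B(r')$, let $p=p(x)\le\infty$ be the least $i\ge1$ with $|x_i|\notin[c/2,\rho)$. When $p$ is finite, put $P(x)=|DR^{p-1}(x_1)|$. Let
\[
p_0=p(0),\qquad K=\sum_{0\le i<p_0}|DR^i(c)|^{-1}\ge1 .
\]
We will use the inequalities
\[
|x_1-c|\le3r^{-0.01}|x|,\qquad \rho/c\ge c^{-1/7}.
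\]
In particular $|x_1-c|\le c^{1.9}$ for $x\in B(r')$. We claim:
\begin{itemize}
\item[(i)] Slow points satisfy \eqref{eq:M1} and \eqref{eq:M2} with $H=4(r')^{-\eps}K$.
\item[(ii)] $P(x)\ge c^{-1/8}$ if $x\in B(r')$ and $p(x)<\infty$.
\item[(iii)] $p_0<\infty$, and for any numbers $\delta_i=O(r^{0.18})$,
\[
\sum_{0\le i<p_0}\frac{1+\delta_i}{DR^i(c)}\ge\frac{\eps K}2 .
\]
\end{itemize}

\smallskip
\emph{The convex case.} Here $R(y)>y$ on $[0,\rho)$. By \eqref{eq:gain} and Lemma \ref{l:res}(2), $R(y)\ge2y$ on $[r^{3/2},\rho)$. Put $x_0=|x|$. The sequence $x_i$ increases and $p$ is finite. Since $x_p\ge\rho$, we must have $x_{p-1}\ge r^{3/2}$, and therefore $x_p\ge2x_{p-1}$.

By convexity, $R'(x_i)\ge(x_{i+1}-x_i)/(x_i-x_{i-1})$ for $1\le i<p$. Hence
\[
DR^{p-i}(x_i)\ge\frac{x_p-x_{p-1}}{x_i-x_{i-1}}\ge\frac{x_p}{2(x_i-x_{i-1})},\qquad1\le i\le p.
\]
Summing the reciprocals gives the second inequality of \eqref{eq:M2}. Taking $i=1$ gives $P(x)\ge\rho/(2x_1)$, which implies (ii).

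For slow $x$, put $m=\max(c,|x|)\le r^{1.4}$. Then $|x|\ge m^2$ and $x_1\le4r^{-0.01}m$. So
\[
|DR^p(x)|\ge|x|^\eps P(x)\ge\tfrac18r^{1.21}m^{2\eps-1}\ge1.8 .
\]

Since $x_1\ge c$, we have $p\le p_0$ and $DR^i(x_1)\ge DR^i(c)$ for $i<p$. So the sum in \eqref{eq:M1} is at most $1+(r')^{-\eps}K$. This proves (i). All the derivatives $DR^i(c)$ are positive, so (iii) holds.

\smallskip
\emph{The concave case.} Here $R\le c$ and $R(c)<-c$. Put $b=|R'(c)|$. Integrating Lemma \ref{l:res}(2) over $[0,c]$ gives
\begin{equation}\label{eq:b}
b\ge2s(1-Cr^{0.19})\ge2+1.9\eps .
\end{equation}
Also $|R'(y)|\ge0.99b\ge1.98$ for $c/2\le|y|<\rho$. This gives \eqref{eq:M1} and the second inequality of \eqref{eq:M2}.

For slow $x$, put $\xi=|x|/c$. Lemma \ref{l:res}(2) gives $c\le\xi\le0.91^{1/\eps}$ and $|R'(x)|\ge\xi^\eps$. Write $x_1=(1-\delta)c$. Then $0\le\delta\le2\xi$ for slow $x$, and $0\le\delta\le c^{0.9}$ for $x\in B(r')$. We show that if $p<\infty$, then
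\begin{equation}\label{eq:P}
P(x)\ge\min\big(\rho/c,\ (2\delta)^{-1/2}\big).
\end{equation}

Suppose first that $|x_p|\ge\rho$, and let $i$ be the last index in $[1,p)$ with $|x_i|\le c$. For $i\le l<p$ we have $x_{l+1}<-c$. By concavity,
\[
|x_{l+1}|\le c-R(x_l)\le|x_l|\,|R'(x_l)|.
\]
Hence $P(x)\ge\rho/c$.

Suppose now that $|x_p|<c/2$. Since $|y|\ge c$ implies $R(y)<-c$, all the $|x_i|$ with $1\le i\le p$ are less than $c$. Moreover
\[
c-|x_{i+1}|\le|R(x_i)-R(c)|\le b\,(c-|x_i|),\qquad 1\le i<p.
\]
So $b^{p-1}\ge1/(2\delta)$, and $P(x)\ge(0.99b)^{p-1}\ge b^{(p-1)/2}$. This proves \eqref{eq:P}.

Claim (ii) follows. For slow $x$ we obtain
\[
|DR^p(x)|\ge\xi^\eps\min\big(c^{-1/7},(4\xi)^{-1/2}\big)\ge1.8,
\]
which completes (i).

The points $R^i(c)$ with $i\ge1$ are smaller than $-c$, and they move to the left at a geometric rate until they leave $B(\rho)$. So $p_0<\infty$ and $K\le2$. For $1\le i<p_0$ we have $DR^i(c)\le-b^i$. By \eqref{eq:b}, the sum in (iii) is at least
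\[
1-\frac1{b-1}-Cr^{0.18}\ge\eps .
\]
This proves (iii).

\smallskip
\emph{Conclusion.} By (i) and Lemma \ref{l:blocks}, (G2) holds at $r'$ and
\[
W(r')\le16K(r')^{-2\eps}W(r).
\]
A point $x\in B(r')$ cannot return to $B(r')$ before time $p(x)k$. So (ii), together with (G2) at $r'$, gives (G1) at $r'$, because $c^{-1/8}\ge(r')^{-\sigma}$.

It remains to prove (G3). By Lemma \ref{l:tent} we may assume $r'<r_*$. For $i<p_0$,
\[
\Lambda_{ik}\,Df^{k-1}(c_{ik+1})=\Lambda_{k-1}\,DR^i(c).
\]
Hence $\Lambda_{ik}=DR^i(c)(1+O(r^{0.19}))$, with an error that does not grow with $i$. Split $S_{p_0k}$ into $p_0$ blocks of length $k$, and apply Lemma \ref{l:res}(3) to $y=c_{ik}$ in each block. By (iii),
\[
S_{p_0k}=S(r)\sum_{i<p_0}\frac{1+O(r^{0.18})}{DR^i(c)}\ge\frac{\eps K}2S(r).
\]
The factor $K$, which is unbounded near a saddle-node, thus occurs in both $W(r')$ and $S_{p_0k}$. Since $r'\le r^{2.8}$ and $r'<r_*$, we get
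\[
W(r')\le640\,\eps^{-1}(r')^{-2\eps}r^{-\sigma/10}S_{p_0k}\le(r')^{-\sigma/10}S_{p_0k}.
\]
Finally, $n(r')\ge p_0k$ and $|\Lambda_{p_0k-1}|\ge P(0)\ge c^{-1/8}$. By \eqref{eq:tail},
\[
|S(r')-S_{p_0k}|\le3c^{1/8}W(r')\le\tfrac12S_{p_0k}.
\]
This gives (G3) at $r'$.
\end{proof}

\begin{prop}\label{p:alt}
Let $f\in\cN$ with $a(f)\ge1.4$. At least one of the following holds.
\begin{enumerate}
\item $f$ has a trapping scale.
\item $f$ has arbitrarily small resonant scales.
\item $\sum_n|\Lambda_n|^{-1}<\infty$, and $S_\infty(w)>0$ for every direction.
\end{enumerate}
If $0$ is periodic, then \textup{(1)} holds.
\end{prop}

\begin{proof}
Suppose that (1) fails. Starting from $r_0$, Lemmas \ref{l:nonres} and \ref{l:escape} give an infinite sequence of good scales with $r_{m+1}\le r_m^{3/2}$. Whenever $n(r_m)$ is finite, $|\Lambda_{n(r_m)-1}|\ge r_m^{-\sigma}$. Hence $n(r_m)\to\infty$, and $0$ is not periodic.

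If (2) also fails, then \eqref{eq:increment} holds at $r=r_m$ for all large $m$. Since $\sum_m r_m^{\sigma/2}<\infty$, the numbers $S(r_m)$ converge to a finite positive limit, and $\sum_n|\Lambda_n|^{-1}<\infty$.
\end{proof}

\section{Renormalization and parameter estimates}\label{s.param}

Fix an admissible family $(f_t)_{t\in I}$. The renormalizations we use have the form
\begin{equation}\label{eq:ren}
\hat f(x)=\frac{f^k(c_kx)}{c_k}=1-\hat\varphi(|x|^s),\qquad\text{with }c_k\Lambda_{k-1}>0 .
\end{equation}
We write $\hat\theta=\log\hat\varphi'$, $\hat a=\hat\varphi(1)$ and $\hat t=\log\hat a$. Note that $d\hat t/dt$ is a weighted average of $\partial_t\hat\theta(y)$ over $y\in[0,1]$.

If $\hat a\le1$, then $\hat f$ maps $[0,1]$ monotonically into itself, and the parameter is of type P.

\subsection{Period doubling}

\begin{lemma}\label{l:doubling}
If $1<a\le1.4$, then \eqref{eq:ren} is defined with $k=2$, and $\hat a<2$. The parameters in this range with $\hat a\ge1$ form an interval. On it, the maps $\hat f$ form an admissible family in $\hat t$, and $d\hat t/dt\ge1.9$.
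\end{lemma}

\begin{proof}
Put $\lambda=a-1=-c_2$ and $z(y)=1-\varphi(\lambda^sy)\in[0.43,1]$. Then $\hat\varphi(y)=(a-\varphi(z^s))/\lambda$, so
\begin{equation}\label{eq:theta2}
\hat\theta(y)=\log s+\eps\log\lambda+\eps\log z+\theta(z^s)+\theta(\lambda^sy).
\end{equation}
In particular $\hat a=(1+o(1))a^2\lambda^\eps<2$.

We have $|(z^s)'|\le a\lambda+o(1)$, $(z^s)''=O(\sigma^2)$ and $a\lambda+\lambda=a^2-1\le0.96$. Therefore
\[
\|\hat\theta'\|+\|\hat\theta''\|\le(a^2-1+o(1))\,\sigma^2a .
\]
When $\hat a\ge1$, the right side is at most $\sigma^2\hat a$. Indeed, for $\lambda\le0.1$ it is less than $\sigma^2$. For $\lambda\ge0.1$ we have $\hat a=(1+o(1))a^2$ and $a^2-1<a-0.1$.

The derivatives $\partial_tz$, $\partial_tz'$ and $\partial_t\lambda^s$ are bounded. Differentiating \eqref{eq:theta2} gives
\[
\partial_t\hat\theta=\eps a/\lambda+2+O(\sigma),\qquad
\|\partial_t\hat\theta'\|\le0.97\sigma+O(\sigma^2).
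\]
So $d\hat t/dt\ge1.9$ on the whole range, and the lemma follows.
\end{proof}

\subsection{Resonant windows}

\begin{lemma}\label{l:window}
Suppose that $a(f_t)\ge1.4$ and that $r$ is a resonant scale of $f_t$. Put
\[
k=n(r),\qquad Q=\sum_{j<k}|\Lambda_j|^{-1},\qquad J=[\,t-r^{1.2}/Q,\ t+r^{1.2}/Q\,].
\]
\begin{enumerate}
\item For $u\in J\cap I$ we have $|c_j(u)|\ge r/2$ for $0<j<k$, and $|c_k(u)|<r/2$.
\item The set $J'=\{u\in J\cap I:|c_k(u)|\le r^{1.3}\}$ is an interval of length at most $r^{0.09}|J|$.
\item The set $J''$ of those $u\in J'$ with $c_k\Lambda_{k-1}>0$ and $1\le\hat a\le2$ is an interval, possibly empty. On it, the maps $\hat f_u$ form an admissible family in $\hat t$, and $d\hat t/du\ge r^{-0.08}/|J|$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $\Lambda_j$ without an argument refers to the parameter $t$. By Lemma \ref{l:res}, $\sum_{j<k}|\Lambda_j|\le r^{-0.01}$. Hence $k\le r^{-0.01}Q$.

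Move $(u,y)$ from $(t,0)$ inside $(J\cap I)\times B(r^{1.2})$. As long as $Df_u^j(f_u(y))$ stays within a factor $2$ of $\Lambda_j$ for all $j<k$, the chain rule gives
\begin{equation}\label{eq:partials}
|\partial_uf_u^j(y)|\le CQ|\Lambda_{j-1}|,\qquad |\partial_yf_u^j(y)|\le C|\Lambda_{j-1}|,\qquad1\le j\le k.
\end{equation}
Then $\sum_{j\le k}|f_u^j(y)-c_j(t)|\le Cr^{1.19}$, and also $k|u-t|\le r^{1.19}$. By \eqref{eq:basic} and $\partial_u\theta=O(1)$,
\[
Df_u^j(f_u(y))=\Lambda_j(1+O(r^{0.19})),\qquad j<k.
\]
So these estimates hold throughout. This proves (1).

The function $w_u$ is a direction for $f_t$, and $Q\le W(r)$. Let $S(r;w_u)$ be the sum $S(r)$ of the map $f_t$ in this direction. By (G3),
\[
S_k(u)=S(r;w_u)+O(r^{0.19}Q)\ge r^{0.01}Q .
\]
By \eqref{eq:velocity}, $\partial_uc_k$ has the sign of $\Lambda_{k-1}$, and $|\partial_uc_k|\ge r^{0.01}Q$. This proves (2).

For (3), we work on the subinterval of $J'$ where $c_k\Lambda_{k-1}>0$. There
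\[
\nu:=\partial_uc_k/c_k\ge r^{-1.29}Q .
\]
Put $\xi_j(u,z)=f_u^{j-1}(1-\varphi_u(z))$ for $0\le z\le r^{1.3}$, and
\[
\Theta_j=\log|\partial_z\xi_j|=\theta_u(z)+\sum_{i=1}^{j-1}\log|f_u'(\xi_i)|.
\]
We have $|\xi_i|\ge r/2$ for $0<i<k$, $|\partial_z\xi_i|\le C|\Lambda_{i-1}|$ and $|\partial_u\xi_i|\le CQ|\Lambda_{i-1}|$. With \eqref{eq:basic}, this gives for $j\le k$
\[
|\partial_z\Theta_j|\le Cr^{-1.01},\qquad|\partial_u\Theta_j|\le CQr^{-1.01}.
\]
Differentiate once more, using $\partial_z^2\xi_i=\partial_z\xi_i\,\partial_z\Theta_i$ and $\partial_u\partial_z\xi_i=\partial_z\xi_i\,\partial_u\Theta_i$. We obtain
\[
|\partial_z^2\Theta_k|\le Cr^{-2.02},\qquad|\partial_u\partial_z\Theta_k|\le CQr^{-2.02}.
\]
Now $\hat\theta(y)=\eps\log|c_k|+\Theta_k(u,|c_k|^sy)$ and $|c_k|\le r^{1.3}$. Therefore
\[
\|\hat\theta'\|+\|\hat\theta''\|\le Cr^{0.29},\qquad
\partial_u\hat\theta=\eps\nu+O(r^{0.28}\nu),\qquad
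\|\partial_u\hat\theta'\|\le Cr^{0.28}\nu .
\]
So $d\hat t/du\ge\eps\nu/2\ge r^{-1.28}Q\ge r^{-0.08}/|J|$. In particular $\hat a$ is increasing, so $J''$ is an interval. The same three estimates show that the renormalized family is admissible on $J''$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
We first check that our conclusions pass from $\hat f$ to $f$, for the renormalizations of Lemmas \ref{l:doubling} and \ref{l:window}. This is clear for type P. We have
\[
c_{ik}=c_k\hat c_i,\qquad \Lambda_{ik-1}=\Lambda_{k-1}\hat\Lambda_{i-1}.
\]
Differentiating the first identity and using \eqref{eq:velocity} gives
\begin{equation}\label{eq:inherit}
S_{ik}=\frac{c_k}{\Lambda_{k-1}}\,\frac{d\hat t}{dt}\,\hat S_i+\frac{\hat c_i\,S_k}{\hat\Lambda_{i-1}} .
\end{equation}
The coefficient of $\hat S_i$ is positive. Since $|f'|\le3$, we also have $|\Lambda_{ik+l}|\ge3^{-k}|\Lambda_{k-1}\hat\Lambda_i|$ for $0\le l<k$. Hence, if $\hat t$ is of type S, so is $t$. Likewise, if $\hat c_i=0$ and $\hat S_i>0$, then $S_{ik}>0$.

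\smallskip
\emph{Proof of (1).} Call a parameter \emph{exceptional} if it is of neither type. Let $m\le\log2$ be the supremum, over all admissible families, of the outer measure of the set of exceptional parameters. Fix an admissible family.

The parameter $a=1$ is of type P. An exceptional parameter with $1<a\le1.4$ has $\hat a\ge1$, and its renormalization is exceptional. By Lemma \ref{l:doubling}, these parameters have outer measure at most $m/1.9$.

Let $E_i$ be the set of parameters with $a\ge1.4$ that have a resonant scale in $(2^{-i-1},2^{-i}]$. It is empty unless $2^{-i}\le2r_0$. Each $t\in E_i$ is the center of an interval $J$ as in Lemma \ref{l:window}. By the Besicovitch covering lemma, a countable subfamily $\mathcal J_i$ of these intervals covers $E_i$ with bounded multiplicity. Thus $\sum_{J\in\mathcal J_i}|J|\le C$.

Let $J\in\mathcal J_i$ have data $r$ and $k$, and let $u\in E_i\cap J$ have a resonant scale $r_u\in(2^{-i-1},2^{-i}]$. Then $r/2<r_u<2r$. By Lemma \ref{l:res}, the first entry of the critical orbit of $f_u$ into $B(r_u)$ lies within $r_u^{1.4}\le r^{1.3}$ of $0$. By Lemma \ref{l:window}(1), this entry occurs at time $k$. So $u\in J'$, and
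\[
|E_i|\le\sum_{J\in\mathcal J_i}|J'|\le C\,2^{-0.09i}.
\]
By the Borel--Cantelli lemma, case (2) of Proposition \ref{p:alt} occurs only on a null set.

Hence almost every exceptional parameter $u$ with $a\ge1.4$ has a trapping scale $r_u$. Choose $i$ and $J\in\mathcal J_i$ for it as above. The first two kinds of trapping give type P. So we have the third kind, which means $c_k\Lambda_{k-1}>0$ and $\hat a\le2$. Since $u$ is not of type P, $\hat a>1$. Thus $u\in J''$, and its renormalization is exceptional.

By Lemma \ref{l:window}(3), the exceptional parameters in $J''$ have outer measure at most $2^{-0.08i}|J|\,m$. Adding all the contributions,
\[
m\le\frac m{1.9}+Cm\sum_{2^{-i}\le2r_0}2^{-0.08i}\le0.6\,m .
\]
Therefore $m=0$.

\smallskip
\emph{Proof of (2).} We use induction on $n$, over all admissible families. For $n=2$ we have $S_2=-w(1)/\Lambda_1>0$. Let $n>2$, so that $a>1$.

If $a\le1.4$, we renormalize by Lemma \ref{l:doubling}. If $a>1.4$, Proposition \ref{p:alt} gives a trapping scale $r$. If $c_k=0$, then $n=k$ and $S_n=S(r)>0$ by (G3). The convex case with $c_k\ne0$ is impossible, because there $R^i(0)$ increases to a fixed point. In the concave case we renormalize by Lemma \ref{l:window}.

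Whenever we renormalize, $0$ has period $n/k\ge2$ for $\hat f$, and this forces $\hat a\ge1$. The induction hypothesis and \eqref{eq:inherit} give $S_n>0$. \qed

\section{Typical and dense behaviour: proof of Theorems A and B}\label{s.AB}

We return to the family \eqref{eq:family}, and choose $s_0$ so that Theorem \ref{t:main} holds for $s\in(1,s_0)$. Parameters $a\le1$ are of type P. By Lemma \ref{l:neutral}, all but countably many parameters of type P are hyperbolic. Hence
\begin{equation}\label{eq:dichotomy}
\text{almost every $a\in(0,2]$ is hyperbolic or of type S.}
\end{equation}

We use the main theorem of Gao and Shen \cite{GaS}. It applies to regular one parameter families of interval maps with non-flat critical points of real order greater than one. For our family it reads as follows.

\begin{thm}[\cite{GaS}]\label{t:GS}
Let $a_*<2$. Suppose that all cycles of $f_{a_*}$ are repelling, that $\sum_n|\Lambda_n|^{-1}<\infty$, and that $\sum_n\partial_af_a(c_n)/\Lambda_n\ne0$ at $a=a_*$. Then $a_*$ is a Lebesgue density point of the set of Collet--Eckmann parameters.
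\end{thm}

\begin{proof}[Proof of Theorem \ref{teoA}]
At a parameter of type S we have $|\Lambda_n|\to\infty$, so all cycles are repelling by Singer's theorem. The last sum in Theorem \ref{t:GS} equals $S_\infty/a>0$. By that theorem and the Lebesgue density theorem, almost every parameter of type S is Collet--Eckmann. Now use \eqref{eq:dichotomy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teoB}]
Hyperbolicity is an open condition. To prove density, we first rewrite the transversality sum. In our family $w=1-f$ and $c_jf'(c_j)=s(c_{j+1}-1)$. At a parameter of type S, put
\[
D=\sum_{j\ge0}\frac1{\Lambda_j},\qquad Z=\sum_{j\ge1}\frac{c_j}{\Lambda_{j-1}}.
\]
The sum $S_\infty=\sum_{j\ge1}(c_{j+1}-1)/\Lambda_j$ equals both $Z/s$ and $Z-D$. Hence
\begin{equation}\label{eq:D}
D=\eps S_\infty>0 .
\end{equation}

Suppose that an open interval $U$ contains no hyperbolic parameter. Then no $c_n$ with $n\ge1$ vanishes on $U$, so each has constant sign there. By \eqref{eq:dichotomy} and Egorov's theorem, there is a set $U'\subset U$ of positive measure, consisting of parameters of type S, on which $\sum_n|\Lambda_n|^{-1}$ converges uniformly.

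The map $f_a$ is linearly conjugate to $g_\beta(y)=\beta-|y|^s$, where $\beta^\eps=a$. Take distinct $a,\tilde a\in U'$, and let $y_n,\tilde y_n$ be the critical orbits of $g_\beta,g_{\tilde\beta}$. Then
\[
\tilde y_{n+1}-y_{n+1}=\tilde\beta-\beta+m_n(\tilde y_n-y_n),
\]
where $m_n$ is the mean of $g'$ between $y_n$ and $\tilde y_n$. These two points lie on the same side of $0$, where $\log|g'|$ is concave. Jensen's inequality gives $|m_n|\ge|g'(y_n)g'(\tilde y_n)|^{1/2}$. Therefore
\begin{equation}\label{eq:dom}
\frac1{|m_1\cdots m_n|}\le\frac12\left(\frac1{|\Lambda_n(a)|}+\frac1{|\Lambda_n(\tilde a)|}\right).
\end{equation}
Solving the recursion,
\[
\frac{\tilde y_{n+1}-y_{n+1}}{m_1\cdots m_n}=(\tilde\beta-\beta)\sum_{j=0}^n\frac1{m_1\cdots m_j}.
\]
The left side tends to zero, so $\sum_{j\ge0}(m_1\cdots m_j)^{-1}=0$.

Choose $a$ not isolated in $U'$, and let $\tilde a\to a$ inside $U'$. By \eqref{eq:dom} the series converges uniformly, so in the limit $D(a)=0$. This contradicts \eqref{eq:D}, and density is proved.

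Monotonicity follows from Theorem \ref{t:main}(2) by the usual argument \cite{MT}. Encode the kneading sequence by $\vartheta_n=\sgn(\Lambda_{n-1}c_n)$, with the lexicographic order. Suppose that $(\vartheta_1,\dots,\vartheta_{n-1})$ is nondecreasing in $a$, so that its level sets are intervals. On a level set with a zero entry, $\vartheta_n=0$. On any other level set, \eqref{eq:velocity} shows that $\sgn(\Lambda_{n-1})c_n$ has positive derivative at each of its zeros. Hence $\vartheta_n$ is nondecreasing on each level set, and the induction continues.

The parameters with a given kneading sequence therefore form an interval. If this interval is not a single point, it contains a hyperbolic parameter.
\end{proof}

\section{Decay of correlations and logarithm law, proof of Theorem C}\label{s.loglaw}

Let $a$ be hyperbolic, and suppose that the attracting cycle does not contain $0$. By \eqref{eq:ext} and the contraction of vertical lines, this cycle gives one or two attracting cycles of $F_a$, which attract almost every point. This is alternative (1). Parameters at which $0$ is periodic are countable, by Theorem \ref{t:main}(2). They are not interior to any interval of such parameters, and each is isolated within its hyperbolic component. So by Theorem \ref{teoB}, alternative (1) holds on an open and dense set.

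By Theorem \ref{teoA}, it remains to prove alternative (2) for Collet--Eckmann parameters. We use the following known facts about such a map $f_a$.
\begin{itemize}
\item It has an absolutely continuous invariant probability, for which almost every point is generic \cite{Ke}. The density is in $L^q$ for some $q>1$ \cite{BRSS}.
\item This measure comes from a Young tower over an interval, with diffeomorphic full branches, bounded distortion and exponential tails. Distances along the tower are exponentially small in the separation time \cite{BLS}.
\item A mixing tower with exponential tails has exponential decay of correlations, for observables that are H\"older in the separation time against bounded observables \cite{Yo}.
\end{itemize}

\emph{Physical measures.} The signs in \eqref{eq:ext} are constant along each branch of the tower. So the extension \eqref{eq:ext} of the tower has at most two ergodic components, and each is again a tower with exponential tails. Each component splits into $p$ cyclically permuted pieces, on which the $p$-th iterate is mixing.

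Projecting, we obtain at most two ergodic absolutely continuous measures $\nu=\frac1p\sum_i\nu_i$ of $T_a$, whose basins cover almost every point. Since vertical lines are contracted, each $\nu_i$ has a unique $F_a^p$-invariant lift $\mu_i$. The measure $\mu=\frac1p\sum_i\mu_i$ is ergodic and physical. The $L^q$ bound makes $\log|x|$ integrable. By (b) of Section \ref{s.flow} the return time is integrable, so $\mu$ generates a physical measure of the flow.

\emph{Decay of correlations.} Let $\Phi,\Psi$ have Lipschitz norm at most one, and put $\Phi_l(x)=\Phi(F_a^l(x,0))$ and $\Psi_l(x)=\Psi(F_a^l(x,0))$. If $n$ and $l$ are multiples of $p$, then by invariance and vertical contraction
\[
\int\Phi\cdot\Psi\circ F_a^n\,d\mu_i=\int\Phi_l\cdot\Psi_l\circ T_a^n\,d\nu_i+O(2^{-l}).
\]
The means of $\Phi_l$ and $\Psi_l$ differ from those of $\Phi$ and $\Psi$ by $O(2^{-l})$. On each branch of $T_a^l$, the function $\Phi_l$ has Lipschitz constant at most exponential in $l$. So its H\"older norm on the tower is at most exponential in $l$. Taking $l$ to be a small fixed fraction of $n$ gives exponential decay of correlations for $(F_a^p,\mu_i)$.

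\emph{Logarithm law.} We follow \cite{Ga}. In this paragraph constants may depend on $a$ and $z_0$. Let $d=d_\mu(z_0)$, $\delta\in(0,1)$ and $B_r=B_r(z_0)$, and let $r$ run over the sequence $2^{-j}$.

The probability that $\tau_r^{F_a}\le r^{-d+\delta}$ is at most $r^{-d+\delta}\mu(B_r)$, which is summable in $j$.

For the opposite bound, choose $i$ with $\mu_i(B_r)\ge\mu(B_r)$. Choose a $(1/r)$-Lipschitz function $\Phi$ with $1_{B_r}\le\Phi\le1_{B_{2r}}$. Bound the correlations at times up to $C\log(1/r)$ by $\mu_i(\Phi)$, and use exponential decay for the later times. For small $r$ this shows that $\sum_{n<N}\Phi\circ F_a^{pn}$ has $\mu_i$-variance at most $CN\mu_i(\Phi)\log(1/r)$. The measures $\mu_i$ are cyclically permuted by $F_a$. By Chebyshev's inequality,
\[
\mu\{\tau_{2r}^{F_a}>p(N+1)\}\le\frac{C\log(1/r)}{N\mu(B_r)} .
\]
With $N=\lceil r^{-d-\delta}\rceil$ this is summable in $j$. The Borel--Cantelli lemma and the monotonicity of $\tau_r$ give the law for $F_a$.

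In a flow box around $z_0$, an orbit that meets the ball of radius $r$ in $\mathbb R^3$ crosses $\Sigma$ within distance $Cr$ of $z_0$. By Birkhoff's theorem, the time of the $n$-th return to $\Sigma$ is almost surely asymptotic to a positive multiple of $n$. So the flow has the same hitting exponent. \qed

\section{Appendix: neutral cycles}\label{s.app}

\begin{lemma}\label{l:neutral}
For every $s>1$, only countably many $a\in(0,2]$ have a cycle with multiplier $\pm1$.
\end{lemma}

\begin{proof}
Consider $f_a$ on the whole real line, for all $a>0$. Doubling the period if necessary, it suffices to fix $n$ and study
\[
Y=\{(a,x):f_a^n(x)=x,\ Df_a^n(x)=1\}.
\]
For $a$ in a compact set, periodic orbits are uniformly bounded. So those in $Y$ stay uniformly away from $0$. Hence $Y$ is a real analytic set whose projection to the $a$-axis is proper.

If this projection is uncountable, $Y$ contains the graph of an analytic function $x(a)$ over an open interval. Take such an interval that is maximal, and let $a_*$ be its right endpoint. For $a>2$ the critical orbit tends to $-\infty$, so $a_*\le2$ by Singer's theorem.

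Let $x_*$ be an accumulation point of $x(a)$ as $a\to a_*$. Since the Schwarzian derivative is negative, $f_{a_*}^n(x)-x$ vanishes to order two or three at $x_*$. Near $(a_*,x_*)$, the Weierstrass polynomial of $f_a^n(x)-x$ therefore has degree at most three. Its discriminant vanishes along a sequence $a\to a_*$, and hence identically.

A polynomial of degree at most three has at most one multiple root. Euclid's algorithm expresses this root as a meromorphic function of $a$. It is bounded, so it is analytic near $a_*$. This function continues $x(a)$ beyond $a_*$, which contradicts maximality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} J. F. Alves, M. Soufi, \emph{Statistical stability and limit laws for Rovella maps}, Nonlinearity 25 (2012).

\bibitem{ACT} A. Arneodo, P. Coullet, C. Tresser, \emph{A possible new mechanism for the onset of turbulence}, Phys. Lett. A 81 (1981).

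\bibitem{ALM} A. Avila, M. Lyubich, W. de Melo, \emph{Regular or stochastic dynamics in real analytic families of unimodal maps}, Invent. Math. 154 (2003).

\bibitem{ALS} A. Avila, M. Lyubich, W. Shen, \emph{Parapuzzle of the Multibrot set and typical dynamics of unimodal maps}, J. Eur. Math. Soc. 13 (2011).

\bibitem{AM} A. Avila, C. G. Moreira, \emph{Statistical properties of unimodal maps: the quadratic family}, Ann. of Math. 161 (2005).

\bibitem{BC} M. Benedicks, L. Carleson, \emph{On iterations of $1-ax^2$ on $(-1,1)$}, Ann. of Math. 122 (1985).

\bibitem{BR} M. Benedicks, A. Rodrigues, \emph{Topological entropy for power-law unimodal maps}, arXiv:2605.12238.

\bibitem{BM} K. Brucks, M. Misiurewicz, \emph{The trajectory of the turning point is dense for almost all tent maps}, Ergodic Theory Dynam. Systems 16 (1996).

\bibitem{BLS} H. Bruin, S. Luzzatto, S. van Strien, \emph{Decay of correlations in one-dimensional dynamics}, Ann. Sci. \'Ecole Norm. Sup. 36 (2003).

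\bibitem{BRSS} H. Bruin, J. Rivera-Letelier, W. Shen, S. van Strien, \emph{Large derivatives, backward contraction and invariant densities for interval maps}, Invent. Math. 172 (2008).

\bibitem{Cl} T. Clark, \emph{Regular or stochastic dynamics in families of higher-degree unimodal maps}, Ergodic Theory Dynam. Systems 34 (2014).

\bibitem{CEL} P. Collet, J.-P. Eckmann, O. E. Lanford, \emph{Universal properties of maps on an interval}, Comm. Math. Phys. 76 (1980).

\bibitem{Ga} S. Galatolo, \emph{Dimension and hitting time in rapidly mixing systems}, Math. Res. Lett. 14 (2007).

\bibitem{GNP} S. Galatolo, I. Nisoli, M. J. Pacifico, \emph{Decay of correlations, quantitative recurrence and logarithm law for contracting Lorenz attractors}, J. Stat. Phys. 170 (2018).

\bibitem{GaS} B. Gao, W. Shen, \emph{Summability implies Collet--Eckmann almost surely}, Ergodic Theory Dynam. Systems 34 (2014).

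\bibitem{GrS} J. Graczyk, G. \'Swi\c atek, \emph{Generic hyperbolicity in the logistic family}, Ann. of Math. 146 (1997).

\bibitem{Ke} G. Keller, \emph{Exponents, attractors and Hopf decompositions for interval maps}, Ergodic Theory Dynam. Systems 10 (1990).

\bibitem{KSS} O. Kozlovski, W. Shen, S. van Strien, \emph{Density of hyperbolicity in dimension one}, Ann. of Math. 166 (2007).

\bibitem{LSS} G. Levin, W. Shen, S. van Strien, \emph{Positive transversality via transfer operators and holomorphic motions with applications to monotonicity for interval maps}, Nonlinearity 33 (2020).

\bibitem{L1} M. Lyubich, \emph{Dynamics of quadratic polynomials, I--II}, Acta Math. 178 (1997).

\bibitem{L2} M. Lyubich, \emph{Almost every real quadratic map is either regular or stochastic}, Ann. of Math. 156 (2002).

\bibitem{MM} M. Martens, W. de Melo, \emph{Universal models for Lorenz maps}, Ergodic Theory Dynam. Systems 21 (2001).

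\bibitem{MS} W. de Melo, S. van Strien, \emph{One-dimensional dynamics}, Springer, 1993.

\bibitem{Me} R. Metzger, \emph{Sinai--Ruelle--Bowen measures for contracting Lorenz maps and flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 17 (2000).

\bibitem{MT} J. Milnor, W. Thurston, \emph{On iterated maps of the interval}, Lecture Notes in Math. 1342, Springer, 1988.

\bibitem{MPS} C. A. Morales, M. J. Pacifico, B. San Martin, \emph{Contracting Lorenz attractors through resonant double homoclinic loops}, SIAM J. Math. Anal. 38 (2006).

\bibitem{Pa} J. Palis, \emph{A global view of dynamics and a conjecture on the denseness of finitude of attractors}, Ast\'erisque 261 (2000).

\bibitem{Ro} A. Rovella, \emph{The dynamics of perturbations of the contracting Lorenz attractor}, Bol. Soc. Brasil. Mat. 24 (1993).

\bibitem{Ts} M. Tsujii, \emph{Positive Lyapunov exponents in families of one dimensional dynamical systems}, Invent. Math. 111 (1993).

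\bibitem{Yo} L.-S. Young, \emph{Recurrence times and rates of mixing}, Israel J. Math. 110 (1999).

\end{thebibliography}

\end{document}
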